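# An Oka principle for connection Laplacians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an Oka principle for Laplace-type systems with arbitrary smooth coefficients. On a connected non-compact manifold of dimension at least two, every continuous section avoiding a subbundle of real codimension at least two is homotopic, through such sections, to a solution. The statement holds with approximation on Runge sets, and it is false in codimension one.

It follows that topology is the only obstruction to framing or generating a complex vector bundle by solutions. In particular, every connection on a trivial bundle over a compact connected manifold with boundary has a globally invertible harmonic gauge, and every Schrödinger equation on such a manifold has a complex solution without zeros. The proof uses complex phases folded along many parallel hypersurfaces.

## 1. Introduction

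This paper concerns the existence of solutions to elliptic systems that degenerate nowhere. Let $(M,g)$ be a compact Riemannian manifold with boundary and let $A$ be a unitary connection on $M\times\mathbb C^m$. A *harmonic gauge* for $A$ is a map $F:M\to GL(m,\mathbb C)$ with
$$d_A^*d_AF=0.\tag{1.1}$$
Cekić [6] introduced these gauges to study the Calderón problem for Yang–Mills connections. They are compatible with the Dirichlet-to-Neumann map, and they make the Yang–Mills equations elliptic. One can solve (1.1) with any boundary value, but $\det F$ may then vanish in the interior. We show that a global harmonic gauge always exists, as a special case of a general principle.

### 1.1. Motivation

The zeros of $\det F$ are the central difficulty in [6]. They are handled there either by continuing across the zero set, for line bundles or analytic metrics, or by making $F$ invertible along one arc at a time. Remark 5.2 of [6] asks for a solution whose determinant vanishes only to finite order. For general systems the determinant can even vanish on an open set without vanishing identically [7].

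Uniqueness in the Calderón problem has since been proved for arbitrary smooth metrics in dimension at least three, with unitary connections of rank two [17] and connections of rank one [5]. These proofs also use harmonic frames, but only near a point. We do not revisit uniqueness here.

The global existence question arises as well in hybrid imaging, where reconstruction formulas divide by a solution [4]. Two general methods are available. Complex geometric optics solutions [18, 10] do not degenerate, but they rely on limiting Carleman weights, which require special geometry [8]. Runge approximation [14, 16] works for every metric, but gives no control outside the set of approximation. Combined with a Whitney reduction it gives families of solutions of full rank, whose size grows with the dimension [1]. For the flat Laplacian in the plane, a zero-free harmonic function $u_1+\overline{u_2}$ is the same as a holomorphic curve $(u_1,u_2)$ missing a totally real plane. That case of our theorem therefore follows from the recent result that $\mathbb C^2\setminus\mathbb R^2$ is an Oka manifold [9].

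### 1.2. The Oka principle

An operator $P$ on a vector bundle is of *Laplace type* if locally
$$P=-g^{jk}\partial_j\partial_k\cdot Id+A^j\partial_j+B,$$
where $g$ is a smooth metric and $A^j,B$ are arbitrary smooth matrices. A compact set $K\subset M$ is *Runge* if no component of $M\setminus K$ is relatively compact. In the next two theorems, $M$ is connected, non-compact, without boundary and of dimension $n\ge2$, and $K$ is a Runge set, possibly empty.

**Theorem 1.1 (Oka principle).** *Let $P$ be of Laplace type on a real vector bundle $E$ over $M$, let $f\in C^\infty(M;E)$, and let $V\subset E$ be a smooth subbundle of codimension at least two. Let $\sigma$ be a continuous section with $\sigma(p)\notin V_p$ for all $p$, which solves $P\sigma=f$ near $K$. Then for every $\varepsilon>0$ there is a homotopy $\sigma_t$, $0\le t\le1$, starting at $\sigma$, such that:*

1. *$\sigma_t(p)\notin V_p$ for all $t$ and $p$;*
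2. *$|\sigma_t-\sigma|<\varepsilon$ on $K$;*
3. *$\sigma_1$ is smooth and $P\sigma_1=f$ on $M$.*

For complex bundles we obtain the analogue of the theorems of Grauert [12] and Forster–Ramspott on holomorphic frames and generators (see [11]).

**Theorem 1.2 (Frames and generators).** *Let $P$ be a complex-linear operator of Laplace type on a complex bundle of rank $m$ over $M$, and let $N\geq1$. Consider an $N$-tuple of continuous sections which has rank $\min(N,m)$ at every point and solves $Pu=0$ near $K$. It is homotopic, through tuples of this rank which stay arbitrarily close to it on $K$, to a tuple of solutions on $M$.*

Thus the least number of solutions spanning every fibre does not depend on $P$. It equals the least number of continuous sections that do so.

**Corollary 1.3 (Global harmonic gauge).** *Let $(M,g)$ be compact and connected, with $\partial M\ne\emptyset$ and $\dim M\ge2$, and let $A$ be a smooth connection on $M\times\mathbb C^m$. Every homotopy class of maps $M\to GL(m,\mathbb C)$ contains a solution of (1.1), smooth up to the boundary.*

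**Corollary 1.4 (Zero-free solutions).** *Let $(M,g)$ be as in Theorem 1.1 or Corollary 1.3, and write $\Delta=\operatorname{div}\nabla$. For every $Q\in C^\infty(M;\mathbb C)$ there is $\varphi\in C^\infty(M;\mathbb C)$ with $\Delta e^{\varphi}=Qe^{\varphi}$. Equivalently, the complex Miura map $\varphi\mapsto\Delta\varphi+\langle d\varphi,d\varphi\rangle$ is onto.*

Theorem 1.1 fails in codimension one, since every real solution of $\Delta u+u=0$ on $\mathbb R^n$ has a zero. We do not treat full frames of real bundles, or the version with parameters.

### 1.3. Non-degeneracy via folded phases

The global scheme is the bumping method of Oka theory [11]. The local step is different, because solutions cannot be multiplied or composed. To push zeros out of a small region, we add a wave which dominates there and is negligible further inside.

Such a wave needs a complex solution of the eikonal equation, and for a smooth metric the Cauchy problem for that equation can in general only be solved formally. The equation has two conjugate branches. We switch between them on slabs of width $\delta$, so that the two ill-posed evolutions cancel on average. This resembles the corrugations of convex integration.

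Adjacent waves nearly cancel at some points. We make their phases agree to order $\delta^4$ on the wall between them, and then their sum stays at least a multiple of $\delta$ times the larger one. An infinite product of Euler provides a profile that passes from the old solution to the wave without creating zeros. The remaining ingredients, progressing wave expansions and Carleman estimates, are classical.

### 1.4. Organisation of the paper

Section 2 collects solvability results, the coordinates and the model profile. Section 3 constructs the folded phases, and Section 4 proves the local result. Theorem 1.1 is proved in Section 5 and its consequences in Section 6. Appendix A contains the estimates for the profile.

## 2. Preliminaries

Until Section 6, $M$ and $P$ are as in Theorem 1.1. A *domain* is a compact submanifold of dimension $n$ with smooth boundary. We write $t_+=\max(t,0)$.

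### 2.1. Solvability on domains

**Lemma 2.1.** *Let $\Omega\subset M$ be a domain and $n<r<\infty$. For $R\in L^r(\Omega;E)$ there is $v\in W^{2,r}(\Omega;E)$ with $Pv=R$ and $\sup|v|\le C\|R\|_{L^r}$.*

*Proof.* The range of $P:W^{2,r}\to L^r$ contains the range of the Dirichlet realisation, so it is closed. An element of its annihilator, extended by zero, solves $P^*\phi=0$ on $M$ and vanishes on $M\setminus\Omega$. It is zero by unique continuation for Laplace-type systems [3]. Now apply the open mapping theorem and Sobolev embedding. ∎

### 2.2. Choosing coordinates

A *box* is a compact set $D\subset M$ which is a product of intervals centred at $0$ in coordinates $(s,y_1,\dots,y_{n-1})$ defined near $D$, with the following properties.

- The inverse metric is a positive multiple of $\partial_s^2+h^{jk}(s,y)\partial_{y_j}\partial_{y_k}$.
- With $x:=y_1$ and $\kappa:=\sqrt{h^{11}}$, we have $\kappa=1$ on $\{x=0\}$ and $0.9<\kappa<1.1$.

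A slight enlargement of a box is again a box.

**Lemma 2.2.** *Let $\psi$ be smooth near $p$, with $d\psi(p)\neq0$. Every neighbourhood of $p$ contains a box $D$ such that, for some $a>0$ and $c'>\psi(p)$,*
$$p\in D^\circ\cap\{x>a\},\qquad D\cap\{\psi\le c'\}\cap\{x\ge-a\}\subset D^\circ .$$

*Proof.* Assume $\psi(p)=0$ and take coordinates $(\psi,p')$ centred at $p$. For small $t$ let $\Sigma_t=\{\psi+t-|p'|^2=0\}$. Choose a function $s$ on $\Sigma_t$ with non-zero differential. Let $x$ be a positive multiple of $\psi+t-|p'|^2$ with $|dx|=|ds|_{\Sigma_t}$ along $\Sigma_t$, and extend $s$ to be constant along $\nabla x$. Then $\langle ds,dx\rangle=0$, and $|ds|=|dx|$ on $\Sigma_t$. Complete $(s,x)$ to coordinates by first integrals of $\nabla s$, with origin at the point $p'=0$ of $\Sigma_t$.

These choices can be made smoothly in $t$, and they give boxes $D_t$ of a fixed small size. For $t=0$, the only point of $D_0\cap\{\psi\le0\}$ with $x\ge0$ is the centre $p$. By compactness there are $a_0,c'>0$ such that $x<-a_0$ on $\partial D_t\cap\{\psi\le c'\}$ for all small $t$. Fix a small $t>0$. Then $x(p)>0$, and we take $a<\min(a_0,x(p))$. ∎

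### 2.3. Solvability with a weight

In a box, and for a parameter $\alpha>0$, put
$$H(z)=\frac{e^{\alpha z}-1}{\alpha},\qquad X=H(x).$$

**Lemma 2.3.** *Let $D'$ be a box, $D''$ a slightly larger one, and $\alpha$ sufficiently large. For large $\mu$ put $\omega=\exp(\mu^2X_+^2/2)$. If $R$ is smooth and $|R|\le\omega$ on $D''$, then $Pv=R$ has a smooth solution in the interior of $D''$ with $|v|\le C\mu^{n+1}\omega$ on $D'$.*

*Proof.* Since $dx\ne0$, for large $\alpha$ the standard Carleman estimate [13, Ch. VIII], [15] gives
$$\lambda^3\|e^{\lambda X}\phi\|^2+\lambda\|e^{\lambda X}\nabla\phi\|^2\le C\|e^{\lambda X}P^*\phi\|^2,\qquad\lambda\ge\lambda_0,$$
for $\phi$ compactly supported in the interior of $D''$. Here the norms are in $L^2$, and the matrix lower order terms have been absorbed. By Hahn–Banach, we can solve $Pv=R$ with $\|e^{-\lambda X}v\|\le C\|e^{-\lambda X}R\|$.

Split $R$ into its restrictions to $\{\mu X\le1\}$ and to the strips $\{k<\mu X\le k+1\}$, $k\ge1$. Use $\lambda=\lambda_0$ for the first piece and $\lambda=k\mu$ for the others. The function $k\mu X-k^2/2$ is at most $\log\omega$ everywhere, and at least $\log\omega-1/2$ on the $k$-th strip. There are $O(\mu)$ pieces, so the sum of the solutions satisfies $\|v/\omega\|\le C\mu$. It is smooth because $R$ is. On balls of radius $\mu^{-2}$ the weight varies by a bounded factor, and the rescaled interior estimate gives the pointwise bound. ∎

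### 2.4. The model profile

For small $\delta>0$ set
$$L=\log(1/\delta),\qquad \beta=\frac{\pi^2}{4L},\qquad q=e^{-\beta},\qquad \omega(\xi)=e^{\xi_+^2/2\beta}.$$
Euler's identity [2, Cor. 2.2] reads
$$\mathcal E(\zeta):=\prod_{j\ge0}\big(1+q^{j+1/2}e^{\zeta}\big)=\sum_{k\ge0}\rho(k)e^{k\zeta},$$
where
$$\rho(t)=e^{-\beta t^2/2}\gamma(t),\qquad \gamma(t)=\prod_{j\ge1}\frac{1-q^{t+j}}{1-q^j}.$$
Fix a smooth function $0\le\chi\le1$, equal to $0$ for $t\le1/2$ and to $1$ for $t\ge1$. Define the entire functions
$$U_j(\zeta)=\int_0^\infty\chi(t)\,t^{-j}\rho(t)\,e^{t\zeta}\,dt,\qquad j\ge-2.$$
Then $U_j'=U_{j-1}$, and Poisson summation gives
$$\sum_{l\in\mathbb Z}U_0(\zeta+2\pi il)=\mathcal E(\zeta)-1.\tag{2.1}$$

The next two lemmas are proved in Appendix A. The first provides a quantitatively zero-free harmonic function in the plane. All constants are independent of $\delta$, and $O(\delta^\infty)$ means $O(\delta^N)$ for every $N$.

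**Lemma 2.4.** *For real $\xi$ and $\theta$ we have $\mathcal E(\xi)\ge\omega(\xi)/2$ and*
$$\big|\mathcal E(\xi+i\theta)+\mathcal E(\xi+i(\pi-\theta))\big|\ge\frac{c\,\delta^{1/2}}{1+\xi_+}\,\mathcal E(\xi).$$
*Moreover, $0\le(\log\mathcal E)'(\xi)\le CL^3$ for $\xi\le3L^2$.*

**Lemma 2.5.** *Let $\zeta=\xi+i\upsilon$ and $N\geq0$. The constants below may depend on $j$ and $N$.*

(a) *We have $|U_j(\zeta)|\le C\delta^{-1}(1+\xi_+)^2\,\omega(\xi)\,(1+\beta|\upsilon|)^{-N}$. If $\xi\le0$, then also $|U_j(\zeta)|\le C\delta^{-1}e^{\xi/2}$.*

(b) *If $|\xi|\le2L^2$, then $|U_j(\zeta)|\le CL^{C}\mathcal E(\xi)(1+|\upsilon|)^{-N}$.*

(c) *There is $\gamma_*=\gamma_*(\delta)\ge1$ such that for $\xi\ge L^2/2$, $|\upsilon|\le\delta^{-1}$ and $j\ge0$,*
$$U_0(\zeta)=\gamma_*\big(e^{\zeta^2/2\beta}+O(\delta^\infty)\omega(\xi)\big),\qquad |U_j(\zeta)|\le\gamma_*\big(|e^{\zeta^2/2\beta}|+O(\delta^\infty)\omega(\xi)\big).$$

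## 3. Folded phases

We work near a box, in a trivialisation of $E$ of rank $m\ge2$. After dividing by a positive function,
$$P=-P_0\cdot Id+A^k\partial_k+B,\qquad P_0=\partial_s^2+h^{jk}\partial_{y_j}\partial_{y_k}.$$
Let $\langle\cdot,\cdot\rangle$ be the complex bilinear form on covectors given by $P_0$. For $l\in\mathbb Z$ put $d_l=s-l\delta$. We only consider those $l$ for which $l\delta$ lies in a fixed small neighbourhood of the range of $s$.

**Lemma 3.1.** *There are smooth complex functions $z_l$, with all derivatives bounded uniformly in $l$ and small $\delta$, such that*
$$\langle dz_l,dz_l\rangle=O(|d_l|^\infty),\tag{3.1}$$
$$z_l=x+(-1)^li\kappa d_l+O(d_l^2+\delta^2),\qquad\partial_sz_l=(-1)^li\kappa+O(|d_l|+\delta^2),\tag{3.2}$$
$$z_l-z_{l+1}=O(\delta^4)\quad\text{on }\{s=(l+\tfrac12)\delta\}.\tag{3.3}$$

*Proof.* Let $\mathcal N(s,y,\eta)=(h^{jk}\eta_j\eta_k)^{1/2}$, which is holomorphic in $\eta$ near $dx$. Given data close to $x$ on $\{s=s_0\}$, each of the equations
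$$\partial_sz^\pm=\pm i\,\mathcal N(s,y,\partial_yz^\pm)$$
has a unique formal power series solution in $d=s-s_0$. We sum it by Borel's lemma, smoothly in $s_0$ and in any parameters of the data. For the data $x$,
$$z^\pm=x\pm i\kappa d+\big(\pm\tfrac i2\partial_s\kappa+b\big)d^2+O(d^3),\qquad b=-\tfrac12\,\partial_\eta\mathcal N\cdot\partial_y\kappa,$$
with coefficients evaluated at $(s_0,y,dx)$. Consider the mismatch
$$\Delta^\pm(s,y,\delta)=z^\pm\big|_{s_0=s-\delta/2}-z^\mp\big|_{s_0=s+\delta/2}.$$
Expanding the coefficients about $s$ gives $\Delta^\pm=\mp\frac i4\delta^2\partial_s\kappa+O(\delta^3)$.

Now replace the data for $z^\pm$ by
$$x+\delta^2\big(\pm\tfrac i8\partial_s\kappa+p_1\big)\pm\delta^3p_2,$$
evaluated at $(s_0,y)$, where $p_1,p_2$ are to be chosen. The term with $\partial_s\kappa$ cancels the mismatch of order $\delta^2$. The term with $p_1$ changes $z^\pm$ by
$$\delta^2\big(p_1(s_0,y)\pm id\,\partial_\eta\mathcal N\cdot\partial_yp_1\big)+O(\delta^2d^2+\delta^4).$$
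The product $\pm d$ is the same for the two functions in $\Delta^\pm$, so the $y$-derivatives cancel to leading order. Hence
$$\Delta^\pm=\delta^3\big(r^\pm-\partial_sp_1\pm2p_2\big)+O(\delta^4),$$
with smooth functions $r^\pm(s,y)$ independent of $p_1,p_2$. Choose $\partial_sp_1=(r^++r^-)/2$ and $p_2=(r^--r^+)/4$. Finally, let $z_l$ be $z^+$ for even $l$ and $z^-$ for odd $l$, with $s_0=l\delta$. ∎

Next we construct the amplitudes. For a holomorphic function $U$, a scalar function $Z$ and a $\mathbb C^m$-valued function $a$,
$$P(U(Z)a)=-U''(Z)\langle dZ,dZ\rangle a-U'(Z)\,T_Za+U(Z)\,Pa,\tag{3.4}$$
where $T_Za=2\langle dZ,da\rangle+(P_0Z)a-(A^k\partial_kZ)a$. Note that
$$T_{H(z)}=H'(z)T_z+H''(z)\langle dz,dz\rangle.$$

Put $e=e_1-ie_2\in\mathbb C^m$. Since $\partial_sz_l\ne0$, power series in $d_l$ and Borel's lemma give functions $a_{l,j}$ with
$$T_{z_l}a_{l,0}=O(|d_l|^\infty),\qquad T_{H(z_l)}a_{l,j}=Pa_{l,j-1}+O(|d_l|^\infty)\quad(j\ge1),\tag{3.5}$$
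$$a_{l,0}=e+O(|d_l|),\qquad a_{l,j}=O(|d_l|)\quad(j\ge1).\tag{3.6}$$
They and their derivatives are bounded uniformly in $l$ and $\delta$. It will be essential that **$z_l$ and $a_{l,0}$ do not depend on $\alpha$.**

## 4. The local result

Define $\pi_0:\mathbb R^m\to\mathbb C$ by $\pi_0(v)=v_1+iv_2$. Then $\pi_0\operatorname{Re}(Ue)=U$ for every $U\in\mathbb C$.

**Theorem 4.1.** *Let $D$ be a box and $a>0$. Let $R$ be a smooth $\mathbb R^m$-valued function near $D$ which vanishes where $x\le a$. For arbitrarily small $\eta>0$ there is a smooth $w$ near $D$ such that*
$$Pw=R,\qquad|1+\pi_0w|\ge\eta\ \text{ on }D,\qquad\|w\|_{C^2(D\cap\{x\le-a\})}\le\eta^2.$$

*Proof.* Fix slightly larger boxes $D\Subset D'\Subset D''$. We choose $\alpha$ large, then an integer $J$, and finally $\delta$ small. Constants in $O(\cdot)$ are independent of $\alpha,J,\delta,l$. Those in $O_\alpha(\cdot)$ may depend on $\alpha$ and $J$. Exponents denoted by $c_\alpha$ depend on $\alpha$ but not on $J$. Put
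$$\nu=\pi/\delta,\qquad\xi=\nu X,\qquad\zeta_l=\nu H(z_l),\qquad\mu^2=\nu^2/\beta=4L/\delta^2.$$
Then $\omega:=\omega(\xi)$ is the weight of Lemma 2.3.

**Step 1: an approximate solution.** Let $\chi_l=\chi_0(d_l/\delta^{9/10})$, where $0\le\chi_0\le1$ is smooth, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Define
$$W=\frac12\operatorname{Re}\sum_l\chi_l\sum_{j=0}^J\nu^{-j}U_j(\zeta_l)\,a_{l,j}.$$
On the support of $\chi_l$, (3.2) and Taylor's formula give
$$\zeta_l=\xi+(-1)^li\,H'(x)\kappa\,\nu d_l+O_\alpha\big(\nu(d_l^2+\delta^2)\big),\tag{4.1}$$
$$\operatorname{Re}H(z_l)=X+H'(x)\big(O(d_l^2+\delta^2)-\tfrac12\alpha\kappa^2d_l^2\big)+O_\alpha(|d_l|^3+\delta^3).$$
For large $\alpha$ the second formula shows that $\operatorname{Re}\zeta_l\le\xi+O_\alpha(\delta)$. As $\xi=O_\alpha(\delta^{-1})$, we get
$$\omega(\operatorname{Re}\zeta_l)\le\delta^{-c_\alpha}\omega.\tag{4.2}$$

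By (3.1), (3.4) and (3.5), the sum defining $PW$ telescopes. Three kinds of terms remain:

- terms with a factor $O_\alpha(|d_l|^\infty)$, where $|d_l|\le\delta^{9/10}$;
- terms with a derivative on $\chi_l$, where $\beta|\operatorname{Im}\zeta_l|\ge\delta^{-1/20}$ by (4.1);
- the terms $\chi_l\nu^{-J}U_J(\zeta_l)Pa_{l,J}$.

By Lemma 2.5(a) and (4.2), the first two kinds contribute $O_\alpha(\delta^\infty)\omega$ and the last contributes $O_\alpha(\delta^{J-c_\alpha})\omega$. Also $R=O_\alpha(\delta^\infty)\omega$, because $R$ is supported in $\{x\ge a\}$. Lemma 2.3 now shows that for any $N$, if $J$ is large and $\delta$ is small, there is $v$ with
$$P(W+v)=R,\qquad|v|\le\delta^N\omega\ \text{ on }D'.\tag{4.3}$$

In the next three steps we prove that, for large $\alpha$,
$$|1+\pi_0W|\ge\delta^{c_\alpha}\omega\quad\text{on }D.\tag{4.4}$$

**Step 2: the region $\xi\le-L^2$.** Here $\omega=1$, and $\operatorname{Re}\zeta_l\le-L^2/2$ by (4.1). Lemma 2.5(a) gives $W=O_\alpha(\delta^\infty)$, and (4.4) follows.

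**Step 3: the region $|\xi|\le L^2$.** Here $x=O_\alpha(\delta L^2)$. Since $\kappa=1$ on $\{x=0\}$, we have $H'(x)\kappa=1+O_\alpha(\delta L^2)$. Put $\zeta_l^0=\xi+(-1)^li\nu d_l$. On the support of $\chi_l$, (4.1) gives
$$\zeta_l-\zeta_l^0=O_\alpha\big(\delta L^2(1+|\nu d_l|)^2\big)=O_\alpha(\delta^{1/2}).$$
By Lemma 2.4, $\mathcal E$ changes by a bounded factor when its real argument changes by this amount.

In the formula for $W$ we now drop the terms with $j\ge1$, replace $a_{l,0}$ by $e$, replace $\zeta_l$ by $\zeta_l^0$, and remove the cut-offs. The numbers $\nu d_l$ form a progression with step $\pi$. So, by Lemma 2.5(b) and (3.6), each operation costs $O_\alpha(\delta L^C)\mathcal E(\xi)$. Therefore
$$\pi_0W=\frac12\sum_{l\in\mathbb Z}U_0(\zeta_l^0)+O_\alpha(\delta L^C)\,\mathcal E(\xi).$$
Apply (2.1) separately to even and odd $l$. With $\theta=\nu s$, we obtain
$$1+\pi_0W=\tfrac12\big(\mathcal E(\xi+i\theta)+\mathcal E(\xi+i(\pi-\theta))\big)+O_\alpha(\delta L^C)\,\mathcal E(\xi).$$
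By Lemma 2.4 the main term has modulus at least $c\delta^{1/2}L^{-2}\mathcal E(\xi)$. Hence $|1+\pi_0W|\ge\delta\omega$.

**Step 4: the region $\xi\ge L^2$.** Put $G=H^2/2$ and $\Psi_l=\zeta_l^2/2\beta=\mu^2G(z_l)$. Write $G',G''$ for the derivatives at the real point $x>0$. Explicitly,
$$G'=\alpha^{-1}e^{\alpha x}(e^{\alpha x}-1),\qquad G''=e^{\alpha x}(2e^{\alpha x}-1),$$
so that
$$G''\ge1,\qquad0\le G'\le G''/\alpha.\tag{4.5}$$
By (3.2),
$$\operatorname{Re}G(z_l)=G(x)+G'\,O(d_l^2+\delta^2)-\tfrac12G''\kappa^2d_l^2+O_\alpha(|d_l|^3+\delta^3).$$
For large $\alpha$ and small $\delta$, (4.5) turns this into
$$\operatorname{Re}\Psi_l=\log\omega-\tfrac12\mu^2G''\kappa^2\big(d_l^2+\vartheta_l(d_l^2+\delta^2)\big),\qquad|\vartheta_l|\le\tfrac1{100}.\tag{4.6}$$

Fix $k$ with $k\delta\le s\le(k+1)\delta$, and put
$$\mathcal M=\max\big(|e^{\Psi_k}|,|e^{\Psi_{k+1}}|\big),\qquad d=\min(|d_k|,|d_{k+1}|)\le\delta/2.$$
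By (4.6), $\mathcal M\ge\delta^{c_\alpha}\omega$. For $l\ne k,k+1$ we have $d_l^2-d^2\ge\delta^2$, and hence $d_l^2+d^2+2\delta^2\le\frac72(d_l^2-d^2)$. Using $\mu^2=4L/\delta^2$ and $\kappa>0.9$ in (4.6), we find
$$|e^{\Psi_l}|\le\mathcal M\exp\big(-\tfrac32L\,(d_l^2-d^2)/\delta^2\big).$$
These terms sum to $O(\delta^{3/2})\mathcal M$. Lemma 2.5(c), (3.6) and (4.2) therefore give
$$\Big|\frac2{\gamma_*}\pi_0W-e^{\Psi_k}-e^{\Psi_{k+1}}\Big|\le\big(C_0\delta+O_\alpha(\delta^{3/2})\big)\mathcal M.\tag{4.7}$$
The constant $C_0$ comes from $a_{l,0}-e$ for $l=k,k+1$, so it is independent of $\alpha$.

It remains to bound the sum of the two main terms from below. Put $\Phi=\Psi_{k+1}-\Psi_k$ and $\tau=s-(k+\frac12)\delta$. By (3.3), $\Phi=O_\alpha(L\delta^2)$ at $\tau=0$. For $l=k,k+1$, (3.2) gives
$$\partial_sG(z_l)=(-1)^li\kappa G'-\kappa^2G''d_l+O(\delta)G'+O_\alpha(\delta^2).$$
Since $d_k-d_{k+1}=\delta$,
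$$\mu^{-2}\partial_s\Phi=-2(-1)^ki\kappa G'+\kappa^2G''\delta+O(\delta)G'+O_\alpha(\delta^2).$$
By (4.5), for large $\alpha$ and small $\delta$ the right side has real part at least $G''\delta/2$ and modulus at most $3G''/\alpha$. Integrating in $s$, with $x$ fixed, we get
$$|\operatorname{Re}\Phi|\ge\tfrac12\delta\,\mu^2G''|\tau|-O_\alpha(L\delta^2),\qquad|\Phi|\le\tfrac3\alpha\,\mu^2G''|\tau|+O_\alpha(L\delta^2).$$

If $|\Phi|\le1$, then $\operatorname{Re}e^\Phi>0$, and so $|e^{\Psi_k}+e^{\Psi_{k+1}}|\ge\mathcal M$. If $|\Phi|>1$, the second inequality gives $\mu^2G''|\tau|\ge\alpha/6$, and the first then gives $|\operatorname{Re}\Phi|\ge\alpha\delta/15$. In both cases
$$|e^{\Psi_k}+e^{\Psi_{k+1}}|\ge\big(1-e^{-\alpha\delta/15}\big)\mathcal M\ge\frac{\alpha\delta}{30}\,\mathcal M.$$
Take $\alpha\ge30(C_0+3)$. Then (4.7) gives $|\pi_0W|\ge\delta\mathcal M\geq\delta^{c_\alpha+1}\omega$. In this region $\omega\ge e^{L^4/2\beta}$, which exceeds every power of $1/\delta$. So adding $1$ does not affect the estimate, and (4.4) is proved.

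**Step 5: conclusion.** With the exponent from (4.4), put $\eta=\delta^{c_\alpha+1}$. Take $N=2c_\alpha+3$ in (4.3) and let $w=W+v$. Since $\omega\ge1$, we have $|1+\pi_0w|\ge\eta$ on $D$. On $D'\cap\{x\le-a/2\}$ we have $Pw=0$, and $|w|\le2\delta^N$ by (4.3) and the estimate of Step 2. Interior estimates give the required $C^2$ bound. ∎

## 5. From the local to the global result

Call a section *admissible* if it avoids $V$ at every point. Fix a compact set $K_0$. For compact sets $K,K'$ we write $K\rightsquigarrow K'$ if the following holds. Every smooth admissible section solving $P\sigma=f$ near $K$ can be deformed, through admissible sections and by an arbitrarily small amount on $K_0$, to a smooth admissible section solving the equation near $K'$. This relation is transitive.

**Lemma 5.1 (One bump).** *Let $K\subset K'$ be compact. Suppose that a box $D$ disjoint from $K_0$ and a number $a>0$ satisfy*
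$$K'\setminus K\subset D^\circ\cap\{x>a\},\qquad K'\cap D\cap\{x\ge-a\}\subset D^\circ .$$
*Then $K\rightsquigarrow K'$.*

*Proof.* Let $\sigma$ be as in the definition. As $D$ is contractible and $V$ has codimension at least two, there is a frame near $D$ with $e_1=\sigma$ and $V\subset\operatorname{span}(e_3,\dots,e_m)$. In this frame $\pi_0\sigma=1$ and $\pi_0V=0$. Define $\iota(t_1+it_2)=t_1e_1+t_2e_2$.

Near $D$, the part of $\operatorname{supp}(f-P\sigma)$ lying in $\{x\le a\}$ misses $K'$. So there is a cut-off $\chi_1$, equal to $1$ near $K'$, such that $R=\chi_1(f-P\sigma)$ vanishes where $x\le a$. Let $w$ be given by Theorem 4.1. Write $1+\pi_0w=e^\varphi$ on $D$, with the branch for which $\varphi=O(\eta^2)$ in $C^2$ on $D\cap\{x\le-a\}$.

Choose $\chi_2\in C_0^\infty(D^\circ;[0,1])$, equal to $1$ near $K'\cap D\cap\{x\ge-a\}$, and set
$$\sigma_t=\sigma+t\chi_2w+\iota\big(e^{t\chi_2\varphi}-1-t\chi_2\pi_0w\big),\qquad0\le t\le1.$$
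On $D$ we have $\pi_0\sigma_t=e^{t\chi_2\varphi}$, which has modulus at least $\eta$. Outside $D$ we have $\sigma_t=\sigma$. Thus all $\sigma_t$ are admissible.

Near $K'\cap D\cap\{x\ge-a\}$ we have $\sigma_1=\sigma+w$, so $P\sigma_1=f$ there. The other points of $K'$ lie in $K$, and near them $\sigma_1-\sigma=O(\eta^2)$ in $C^2$. Hence $P\sigma_1-f=O(\eta^2)$ on a neighbourhood of $K'$ which does not depend on $\eta$.

Let $\chi_3$ be a cut-off supported in that neighbourhood and equal to $1$ near $K'$. By Lemma 2.1 we can solve $Pv=\chi_3(f-P\sigma_1)$ near $\operatorname{supp}\chi_3$, with $v$ smooth and $v=O(\eta^2)$. On $\operatorname{supp}\chi_3$ the distance from $\sigma_1$ to $V$ is at least $c\eta$. So for small $\eta$ the linear homotopy from $\sigma_1$ to $\sigma_1+\chi_3v$ is admissible. The last section solves the equation near $K'$, and the total change on $K_0$ is $O(\eta^2)$. ∎

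**Lemma 5.2 (Crossing a collar).** *Let $\Omega\subset\Omega'$ be domains such that $\Omega'\setminus\Omega^\circ\cong\partial\Omega\times[0,1]$ is a collar and $K_0\subset\Omega^\circ$. Then $\Omega\rightsquigarrow\Omega'$.*

*Proof.* Extend the collar slightly at both ends. Let $\psi$ be the collar coordinate and $\Omega_c$ the domain bounded by $\{\psi=c\}$.

Fix $c\in[0,1]$. By Lemma 2.2, finitely many sets $D_i^\circ\cap\{x>a_i\}$ cover $\{\psi=c\}$, where the boxes $D_i$ lie in the extended collar, miss $K_0$, and come with numbers $c_i'>c$. Choose compact subsets $O_i$ of these sets whose interiors still cover. Take $b>0$ so small that $c+b\le\min c_i'$ and $\{|\psi-c|\le b\}\subset\bigcup O_i$. Lemma 5.1 applies to each consecutive pair of the sets
$$\Omega_{c-b}\cup\big(\{|\psi-c|\le b\}\cap(O_1\cup\dots\cup O_j)\big),\qquad j=0,1,\dots.$$
Hence $\Omega_{c-b}\rightsquigarrow\Omega_{c+b}$. The lemma follows by compactness of $[0,1]$. ∎

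The next step takes care of all changes of topology at once. As in the Hartogs–Rosenthal theorem, an error supported on a set of small volume can be removed at a small cost.

**Lemma 5.3.** *If $K_0$ is Runge and $\Omega'$ is a domain containing $K_0$ in its interior, then $K_0\rightsquigarrow\Omega'$.*

*Proof.* Let $\sigma$ be a smooth admissible section which solves the equation near $K_0$. Choose a Runge domain $\Omega_0\Subset\Omega'^{\circ}$, containing $K_0$ in its interior, on which $P\sigma=f$. To obtain one, take a small smooth neighbourhood of $K_0$ and open each of its finitely many holes by a thin channel missing $K_0$.

Every component of $\mathcal W=\Omega'\setminus\Omega_0^\circ$ meets $\partial\Omega'$. Solve
$$\Delta\psi=b\ \text{ in }\mathcal W,\qquad\psi|_{\partial\Omega_0}=0,\qquad\psi|_{\partial\Omega'}=1.$$
For a small constant $b>0$, Hopf's lemma shows that $\nabla\psi$ points strictly out of $\Omega_0$ and out of $\Omega'$ along their boundaries. Extend $\nabla\psi$ to a compactly supported vector field vanishing near $K_0$. Let $\phi_t$ be its flow and put $\Omega^T=\phi_{-T}(\Omega')$. For $T>0$, the set $\Omega'\setminus(\Omega^T)^\circ$ is a collar and $K_0\subset(\Omega^T)^\circ$.

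The forward orbit of a point of $\Omega^T\setminus\Omega_0$ stays in $\mathcal W$ up to time $T$, and the divergence of the field there is $b$. Hence
$$\operatorname{vol}(\Omega^T\setminus\Omega_0)\le e^{-bT}\operatorname{vol}(\Omega').$$
It follows that $1_{\Omega^T}(f-P\sigma)\to0$ in $L^r$ as $T\to\infty$. By Lemma 2.1 there are $v_T$, tending to zero uniformly on $\Omega'$, such that $\sigma+v_T$ is a smooth solution in the interior of $\Omega^T$.

Multiply $v_T$ by a cut-off with values in $[0,1]$, supported in that interior and equal to $1$ near $\Omega^{T+1}$. For large $T$ this gives an arbitrarily small admissible deformation of $\sigma$ to a solution near $\Omega^{T+1}$. Now apply Lemma 5.2. ∎

*Proof of Theorem 1.1.* After a small deformation which fixes $\sigma$ near $K$, we may assume that $\sigma$ is smooth. Exhaust $M$ by Runge domains $K_j$, $j\geq1$, with $K_j\subset K_{j+1}^\circ$ and $K_0:=K\subset K_1^\circ$. Lemma 5.3 gives admissible sections $\sigma^0=\sigma,\sigma^1,\dots$, where $\sigma^j$ solves the equation near $K_j$. It also gives admissible homotopies from $\sigma^j$ to $\sigma^{j+1}$ which move by less than $\varepsilon_j$ on $K_j$. We choose
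$$\varepsilon_j=2^{-j-2}\min\Big(\varepsilon,\ \min_{i\le j}\ \inf_{K_i}\operatorname{dist}(\sigma^i,V)\Big).$$
Then $\sigma^j$ converges locally uniformly to an admissible section, which is a smooth solution by elliptic regularity. Running the $j$-th homotopy during the time interval $[1-2^{-j},1-2^{-j-1}]$ gives the required deformation. ∎

## 6. Frames and harmonic gauges

*Proof of Theorem 1.2.* Let the tuple be $(\sigma_1,\dots,\sigma_N)$. We may assume it is smooth.

Suppose first that $N\le m$, and that $\sigma_1,\dots,\sigma_{j-1}$ have already been made global solutions. Their complex span $V$ has real codimension $2(m-j+1)\ge2$. Apply Theorem 1.1 to $\sigma_j$ and $V$, with approximation on a Runge domain $K_1$ which is a neighbourhood of $K$ and near which all the sections are solutions.

Forgetting the last $N-j$ vectors of an independent tuple is a fibre bundle projection. So the homotopy of $\sigma_j$ lifts to a homotopy of independent $N$-tuples. Since $\sigma_j$ moves very little on $K_1$, the lift can be chosen to fix $\sigma_{j+1},\dots,\sigma_N$ there. Shrink $K_1$ and continue by induction.

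Now let $N>m$. The tuple defines a surjection $M\times\mathbb C^N\to E$, with kernel $E'$. Let $\sigma_j'$ be the orthogonal projection of the $j$-th basis vector to $E'$. Then the sections $\sigma_j\oplus\sigma_j'$ form a frame of $E\oplus E'$.

Choose a Laplace-type operator $P'$ on $E'$ with the same metric as $P$. Define a bundle map $B:E\oplus E'\to E'$ by $B(\sigma_j\oplus\sigma_j')=-P'\sigma_j'$. The operator
$$\widetilde P(u\oplus u')=Pu\oplus\big(P'u'+B(u\oplus u')\big)$$
is of Laplace type and annihilates the frame near $K$. Apply the first case to $\widetilde P$ and project to $E$. ∎

*Proof of Corollaries 1.3 and 1.4.* If $M$ is compact with boundary, attach an open collar and extend all the data smoothly. Corollary 1.3 is then Theorem 1.2 with $N=m$ and $K=\emptyset$. For Corollary 1.4, deform the constant function $1$ to a zero-free solution of $\Delta u=Qu$. This solution is homotopic to a constant in $\mathbb C\setminus\{0\}$, so it has a logarithm. ∎

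**Remark 6.1 (Yang–Mills connections).** Let $A$ be unitary, let $F$ be given by Corollary 1.3, and put $A'=F^{-1}dF+F^{-1}AF$. By [6, Lemma 4.1], the gauge condition
$$d^*A'=g^{jk}A'_jA'_k$$
now holds on all of $M$. If $A$ is Yang–Mills, then $A'$ solves an elliptic system with scalar principal part on all of $M$, with no smallness assumption on the curvature.

Complex gauges are needed here. If $F$ were unitary, the left side above would be skew-Hermitian and the right side negative semidefinite. This would force $A'=0$.

**Remark 6.2 (Partial data).** Suppose that $A$ is unitary and $\partial M$ is connected, and let $\Gamma\subset\partial M$ be open and non-empty. Apply the Runge theorem [6, Corollary B.2] to the columns of $F$ on the complement of a thin collar. This gives a solution of (1.1) with boundary value supported in $\Gamma$ which is invertible on any prescribed compact subset of the interior. Lemma 6.1 of [6] is the case of an embedded arc.

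## Appendix A. Estimates for the profile

*Proof of Lemma 2.4.* Since $\gamma\ge1$ on $[0,\infty)$, the term of the series with $k$ nearest to $\xi_+/\beta$ gives $\mathcal E(\xi)\ge e^{-\beta/8}\omega(\xi)$. Put
$$r_j=q^{j+1/2}e^\xi,\qquad S=\sum_j\min(r_j,1),\qquad S_1=\sum_{r_j\le1}r_j.$$
At most $\xi_+/\beta+1$ of the $r_j$ exceed $1$, and $S_1\le C/\beta$. If some $r_j$ exceeds $1$, then $S_1\ge q/(1-q)\ge1/(2\beta)$. Thus
$$S\le C(1+\xi_+)/\beta,\qquad S\le C(1+\xi_+)S_1.\tag{A.1}$$
As $(\log\mathcal E)'=\sum r_j/(1+r_j)\le S$, the last assertion of the lemma follows.

For the lower bound we compare the two products factor by factor, as in the Hermite–Biehler theorem. By symmetry, assume $\theta=\pi/2-\tau$ with $0\le\tau\le\pi/2$. Let
$$\mathcal R=\frac{\mathcal E(\xi+i(\pi-\theta))}{\mathcal E(\xi+i\theta)}=\prod_j\frac{1+r_j(-\sin\tau+i\cos\tau)}{1+r_j(\sin\tau+i\cos\tau)}.$$
With $u_j=2r_j\sin\tau/(1+r_j^2)$, we have
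$$-\log|\mathcal R|=\frac12\sum_j\log\frac{1+u_j}{1-u_j}\ge\sum_ju_j\ge S_1\sin\tau .$$

The argument of the $j$-th factor is at most $C\tau\min(r_j,1)$ in absolute value. Indeed, if $\tau\le\pi/3$ or $r_j\le1/2$, then $|1+r_jv|\ge\frac12\max(1,r_j)$ along the arc of unit vectors $v$ joining $\pm\sin\tau+i\cos\tau$ through $i$, and we integrate the logarithmic derivative. In the remaining case the bound is trivial.

If $\operatorname{Re}\mathcal R\ge0$, then $|1+\mathcal R|\ge1$. Otherwise $C\tau S\ge\pi/2$, and (A.1) gives $-\log|\mathcal R|\ge c/(1+\xi_+)$. In both cases
$$|1+\mathcal R|\ge\frac{c}{1+\xi_+}.$$
Finally, $|\mathcal E(\xi+i\theta)|\ge|\mathcal E(\xi+i\pi/2)|$, and
$$\log\frac{\mathcal E(\xi)}{|\mathcal E(\xi+i\pi/2)|}=\sum_j\frac12\log\Big(1+\frac1{\cosh\log r_j}\Big)\le\frac{\pi^2}{8\beta}+\log\sqrt2=\frac L2+\log\sqrt2 .$$
Here we used that $\frac12\log(1+1/\cosh u)$ is unimodal, with maximum $\log\sqrt2$ and integral $\pi^2/8$, and that the points $\log r_j$ have spacing $\beta$. ∎

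*Proof of Lemma 2.5.* Let $\ell(u)=\log(1-e^{-u})$, so that $\log\gamma(t)=\sum_{j\ge1}\ell(\beta(t+j))+\mathrm{const}$. Put $\gamma_\infty=\prod_{j\ge1}(1-q^j)^{-1}$. For $t\ge0$,
$$1\le\gamma(t)\le\gamma_\infty\le e^{\pi^2/6\beta}=\delta^{-2/3},\qquad1-\gamma(t)/\gamma_\infty\le\beta^{-1}e^{-\beta t}.\tag{A.2}$$
The bounds $|\ell^{(k)}(u)|\le C_ku^{-k}e^{-u/2}$ and $|\ell''(u)|\le u^{-2}$ give
$$|(\log\gamma)^{(k)}|\le C_k/\beta\quad(k\ge1),\qquad|(\log\rho)''|\le3.\tag{A.3}$$
Integrating by parts against $e^{it\upsilon}$, we obtain
$$|U_j(\zeta)|\le C(1+\beta|\upsilon|)^{-N}\int_{1/2}^\infty(1+|\beta t-\xi|)^N(1+t)^2\rho(t)e^{t\xi}\,dt.\tag{A.4}$$

(a) Use $\gamma\le\delta^{-2/3}$. For $\xi\ge0$, completing the square bounds the integral in (A.4) by $C\delta^{-2/3}\beta^{-5/2}(1+\xi)^2\omega(\xi)$. For $\xi\le0$, use that $(1+|\xi|)^Ne^{t\xi}\le C$ and $e^{t\xi}\le e^{\xi/2}$ when $t\ge1/2$.

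(b) Here $(1+|\beta t-\xi|)^N(1+t)^2\le CL^Ce^{t/L^3}$. Put $\xi'=\xi+L^{-3}$. By (A.3), on each interval $[k,k+1]$ the function $\rho(t)e^{t\xi'}$ is at most $e^{3/8}$ times its larger endpoint value. Its integral is therefore at most $C\mathcal E(\xi')$, and $\mathcal E(\xi')\le C\mathcal E(\xi)$ by Lemma 2.4. Insert this in (A.4).

(c) Put $\gamma_*=\gamma_\infty\sqrt{2\pi/\beta}$. In this range $e^\xi\le e^{-\xi}\omega(\xi)$ and $e^{-\xi}=O(\delta^\infty)$. By (A.2),
$$U_j(\zeta)=\gamma_\infty\int_1^\infty t^{-j}e^{-\beta t^2/2+t\zeta}\,dt+O\big(\gamma_*\beta^{-1}e^{-\xi}\omega(\xi)\big).$$
For $j=0$, extending the integral to $\mathbb R$ changes it by at most $e^\xi$, and the first formula follows.

For $j\ge0$, deform the contour to run from $1$ to $1+i\upsilon/\beta$ and then horizontally. On this contour $|t^{-j}|\le1$. The vertical part contributes at most $e^\xi|\upsilon|/\beta$, and the horizontal part at most $\sqrt{2\pi/\beta}\,|e^{\zeta^2/2\beta}|$. This proves the second formula. ∎
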